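# Circular Furstenberg sets, Wolff's tangency problem, and helical maximal functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the multiscale structure of a configuration of plane curves is described by a one-dimensional system of particles that can only slow down. We use this to prove the circular Furstenberg conjecture and to obtain the sharp exponent 4/3 in Wolff's count of tangency rectangles. We also obtain sharp point–curve incidence bounds for polynomially separated configurations. Finally, we find the critical $L^p$ exponent of the helical maximal function for every set of dilations in $[1,2]$, in every dimension.

## 1. Results

Wan [Wa] proved sharp bounds for maximal Hilbert transforms along dilates of a monomial curve. His range of $p$ was the one then known for the maximal average, and he asked what happens for smaller $p$ when the dilations are sparse. Since the work of Bourgain and Wolff, such questions have been tied to the way thin neighbourhoods of curves meet and touch. We prove a structure theorem for such configurations (Theorem 5) and deduce four results from it.

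Fix $n\ge2$ and $K\ge1$. A *family of order $n$* is a set $\mathcal F$ in the ball of radius $K$ of $C^n[0,1]$ such that every difference $g$ of two members satisfies
$$|g^{(n)}(s)|\le K\max_{j<n}|g^{(j)}(s)|\qquad(0\le s\le1).$$
We give $\mathcal F$ the $C^{n-1}$ metric. By Gronwall's inequality, the $(n-1)$-jet at any point embeds $\mathcal F$ bi-Lipschitzly in $\mathbb R^n$.

Bounded sets of polynomials of degree less than $n$ have order $n$. After localization, circles have order 3, since they solve $f'''=3f'(f'')^2/(1+(f')^2)$. The same holds for all smooth cinematic families.

### Furstenberg sets

**Theorem 1.** *Let $0<u\le1$, and let $\mathcal F$ be a nonempty family of order $n$ with $\dim_H\mathcal F\ge v$. If $E\subset\mathbb R^2$ meets the graph of every $f\in\mathcal F$ in a set of Hausdorff dimension at least $u$, then*
$$\dim_HE\ \ge\ u+\min\Big\{v,\ \frac{v+(n-1)u}{n},\ 1\Big\}.$$
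*In particular, every circular $(u,v)$-Furstenberg set has dimension at least $\min\{u+v,\frac{5u+v}3,u+1\}$.*

The last statement is the circular Furstenberg conjecture of Green, Harris, Ou, Ren and Tammen [GHORT]; see also [X]. It was known in these cases:

- $u=1$, by Wolff [W2];
- $v\le u$, by Fässler–Liu–Orponen [FLO], extended to higher order by Zahl [Z];
- $2u+v\ge3$, by Xie [X].

In the range $u<v<3-2u$ only weaker bounds were known [Li, FLO, GHORT]. For lines, Theorem 1 is the theorem of Orponen–Shmerkin and Ren–Wang [OS, RW], which we use.

### Incidences

**Theorem 2.** *Take $N$ $\delta$-separated members of a family of order $n$, and $M$ $\delta$-separated points. The number of incidences is at most*
$$C_{\varepsilon,n,K}\,\delta^{-\varepsilon}\Big(N+\sum_{r=1}^nM^{\frac2{r+1}}N^{1-\frac2{r(r+1)}}\Big).$$

For circles and parabolas the main term is $M^{1/2}N^{5/6}$. Without separation, the classical main term is $M^{6/11}N^{9/11}$, up to a logarithm [AS, MT]; see [SZ] for higher order. That bound rests on cutting the curves into about $N^{3/2}$ pseudosegments, a number recently lowered to $O(N^{1.445})$ [Cut]. Our main term is the one that $N^{4/3}$ cuts would give.

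Every term of the sum is needed. The $r$-th is attained by Elekes's example, rescaled: the grid $\{1,\dots,L\}\times\{1,\dots,H\}$ and the polynomials $\sum_{j<r}c_js^j$ with integers $1\le c_j\le H/(rL^j)$.

### Tangencies

Let $2\le k<n$. A *rectangle* $R$ is the vertical $\delta^k$-neighbourhood of the graph of a polynomial $\phi_R$ of degree less than $k$, over an interval $I_R=[0,1]\cap[s_R-\delta,s_R+\delta]$ with $s_R\in[0,1]$. A function $f$ is *tangent* to $R$ if $|f-\phi_R|\le K\delta^k$ on $I_R$. Two rectangles are *comparable* if $|s_R-s_{R'}|\le\delta$ and $|\phi_R-\phi_{R'}|\le\delta^k$ on $I_R\cup I_{R'}$.

**Theorem 3.** *Let $\mathcal F_1,\mathcal F_2$ be finite subsets of a family of order $n$. Let $\mathcal R$ be a set of pairwise incomparable rectangles, each tangent to at least $\mu_i\ge1$ members of $\mathcal F_i$ for $i=1,2$. Suppose that $|(f_1-f_2)^{(k)}(s_R)|\ge1/K$ whenever $f_1\in\mathcal F_1$ and $f_2\in\mathcal F_2$ are tangent to $R\in\mathcal R$. Then*
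$$|\mathcal R|\le C_{\varepsilon,n,K}\,\delta^{-\varepsilon}\Big(\frac{|\mathcal F_1|}{\mu_1}+\frac{|\mathcal F_2|}{\mu_2}\Big)^{1+\frac2{k(k+1)}}.$$

If $k=n-1$ and $\operatorname{dist}(\mathcal F_1,\mathcal F_2)\gtrsim1$, the hypothesis on $k$-th derivatives is automatic for small $\delta$. For circles this is Wolff's bipartite setting [W2], and the exponent is $4/3$ in place of his $3/2$. Maldague and Ortiz [MO] obtained $4/3$ for $N$ well-spaced circles when $\delta\ge N^{-1/3}$. For general $k$, the known exponent was $1+1/k$, under a broadness hypothesis [Z].

Our exponent is sharp. Let $\mathcal F_1$ consist of the polynomials $\sum_{j<k}c_jL^{j-k}s^j$ with integers $|c_j|\le CL^{k-j}$, and let $\mathcal F_2=s^k+\mathcal F_1$. Then $|\mathcal F_i|\sim L^{k(k+1)/2}$. A positive proportion of the $f\in\mathcal F_1$ touch $f+(s-i/L)^k\in\mathcal F_2$ for every $1\le i\le L$.

Theorem 3 also applies to Wolff's problem on exact tangencies [W1]: *$N$ $\delta$-separated curves from a family of order 3 have $O(\delta^{-\varepsilon}N^{4/3})$ $\delta$-separated points of tangency.* To see this, sort the tangent pairs by their dyadic distance $r$ and cover the family by boundedly overlapping balls of radius $r/10$. Apply Theorem 3 at scale $c\delta$ to each relevant pair of balls, after the map $f\mapsto(f-f_0)/r$, and sum. For comparison, [ESZ] gives $N^{3/2}$ without separation, and [MO] gives $N^{25/18+\varepsilon}$ for well-spaced circles.

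### Maximal functions

Let $d\ge2$, and let $\gamma:[0,1]\to\mathbb R^d$ be smooth with $\det(\gamma',\dots,\gamma^{(d)})\ne0$. Fix a nonzero, nonnegative $\chi\in C_c^\infty(0,1)$. Put
$$A_\lambda F(z)=\int F(z+\lambda\gamma(s))\chi(s)\,ds,\qquad M_UF=\sup_{\lambda\in U}|A_\lambda F|.$$

**Theorem 4.** *Let $U\subset[1,2]$ have upper Minkowski dimension $\beta$. Then $M_U$ is bounded on $L^p(\mathbb R^d)$ for $p>\max\{1+\beta,d\beta\}$, and unbounded for $1\le p<\max\{1+\beta,d\beta\}$.*

For circles this is due to Seeger, Wainger and Wright [SWW]. The case $U=[1,2]$ is the range $p>d$. That was proved in [Bo] for $d=2$, in [KLO1, BGHS] for $d=3$, in [GMO] for $d=4$, and by Gan, Oh and Shin [GOS] for all $d$. Our proof does not use [GOS]. The problem of restricted dilation sets is raised in [RS], and is the positive-operator form of Wan's question.

**Scope.** We do not claim that the middle term in Theorem 1 is sharp for $n\ge3$. The bounds for exact incidences and tangencies are useful only under polynomial separation. We do not treat the endpoint in Theorem 4, or the transfer of that theorem to Hilbert transforms.

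**Sources of ideas.** Branching functions are standard in this area [OS], and submodular ones in several parameters appear in [CPZ]. Reducing a higher-order problem to planar steps by Taylor expansion follows the spirit of [GLYZ]. The particle system is modelled on kinetic formulations of conservation laws [Br, LPT]. The block argument in §4 adapts Besicovitch's argument on sums of sequences [Be].

## 2. The branching function

We argue along sequences $\delta\to0$. Write $A\lessapprox B$ for $A\le\delta^{-o(1)}B$, and $A\approx B$ if this holds in both directions. A *configuration* is a sequence of finite sets $\Omega$ with $|\Omega|\le\delta^{-O(1)}$, together with maps $f:\Omega\to\mathcal F$ and $s:\Omega\to[0,1]$. The family $\mathcal F$ may vary with $\delta$, but $n$ and $K$ are fixed.

Let $\mathcal D$ be the convex cone of all $w=(a,b)=(a_0,\dots,a_{n-1},b)$ such that
$$b\ge0,\qquad a_j-a_{j+1}\le b,\qquad a_{n-1}-a_j\le b\qquad(0\le j\le n-2).$$
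It is closed under the coordinatewise maximum $\vee$. We write $e_0,\dots,e_{n-1},e_b$ for the coordinate vectors, $\mathbf 1=(1,\dots,1)\in\mathbb R^n$, and $|w|$ for the $\ell^1$ norm.

Let $w\in\mathcal D$, and let $g$ be a difference of members of $\mathcal F$. The vector $Y=(\delta^{-a_j}g^{(j)})_{j<n}$ satisfies $|Y'|\lesssim\delta^{-b}|Y|$. Hence
$$|Y(s)|\sim|Y(\tilde s)|\quad\text{when }|s-\tilde s|\lesssim\delta^b.\tag{2.1}$$

Let $s_b$ be the interval of the $\delta^b$-grid that contains $s$, and let $s_*$ be its left endpoint. Let $\mathcal P_w$ be the partition of $\Omega$ according to $s_b$ and the integer parts of $\delta^{-a_j}f^{(j)}(s_*)$, $j<n$. Below, "determines" means "determines up to $O(1)$ choices". By (2.1):

- If $w\le w'$, then $\mathcal P_{w'}$ determines $\mathcal P_w$, and a cell of $\mathcal P_w$ meets $O(\delta^{-|w'-w|})$ cells of $\mathcal P_{w'}$.
- $\mathcal P_w$ and $\mathcal P_{w'}$ together determine $\mathcal P_{w\vee w'}$.

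**Uniformization.** Fix a countable list of partitions that is closed under common refinement. It should contain $\mathcal P_w$ for all rational $w$, the partition by the value of $f$, and any others we need. We may pass to subsets of relative size $\approx1$ on which, for each listed partition, all nonempty cells have the same size up to a factor $\delta^{o(1)}$.

To see this, take the first $L$ partitions. Pigeonhole to a subset of relative size $\epsilon\ge(\log1/\delta)^{-O(L)}$ whose points lie in cells of size between $N_i$ and $2N_i$ in the $i$-th partition. Then repeatedly delete any cell of the $i$-th partition that has fewer than $\epsilon N_i/(2L)$ remaining points. This removes at most half of the subset. Finally let $L\to\infty$ slowly.

Along a subsequence, each listed partition $\mathcal P$ now has $\approx\delta^{-\mathsf H(\mathcal P)}$ cells. The number $\mathsf H(\mathcal P)$ is also the limit of the Shannon entropy divided by $\log(1/\delta)$, so the usual entropy inequalities hold. Define
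$$G(w)=\mathsf H(\mathcal P_w),\qquad\Sigma(b)=\mathsf H(s_b\mid f),\qquad\tau=\Sigma'\in[0,1],$$
extending $G$ and $\Sigma$ by continuity. Since conditioning decreases entropy, we have the following for $h>0$ and points of $\mathcal D$.

**(G1)** If $w\le w'$, then $0\le G(w')-G(w)\le|w'-w|$.

**(G2)** If $w\le w'$ and $w_j=w'_j$, then $G(w'+he_j)-G(w')\le G(w+he_j)-G(w)$. Here $j=b$ is allowed.

**(G3)** $G(a,b+h)-G(a,b)\ge\Sigma(b+h)-\Sigma(b)$.

## 3. The particle system

For a *position* $x\in\mathbb R$ and a *time* $t\ge0$, put
$$w(x,t)=(x,\ x-t,\ \dots,\ x-(n-1)t,\ t),\qquad\Phi(x,t)=G(w(x,t)).$$
Thus $\Phi(x,0)$ is the entropy of the curve $f$ at scale $\delta^x$, and it vanishes for $x\le0$. Likewise $\Phi(x,x)$ is the entropy of the point $(s,f(s))$ at scale $\delta^x$.

A *particle* is given by a starting point $\xi(0)$ and times $\infty\ge t_0\ge\dots\ge t_{n-1}\ge t_n=0$. It has *speed* $j$ during $[t_{j+1},t_j)$. From time $t_0$ on it is *dead* and does not move. Its position is
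$$\xi(t)=\xi(0)+\sum_{j\ge1}\min(t,t_j).$$

Informally, a particle of speed $j$ is a unit of information stored in $f^{(j)}$. A change of size $\delta^a$ in $f^{(j)}$ changes $f$ by $\delta^{a+jt}$ over an interval of length $\delta^t$.

**Theorem 5.** *There are measurable functions $\rho_0,\dots,\rho_{n-1},q$ of $(x,t)$ with values in $[0,1]$, and a locally finite measure $\mathbf m$ ("mass") on particles, with the following properties.*

*(a) For almost every $(x,t)$ there is a sequence $h\to0$ along which*
$$G(w(x,t)+w')=\Phi(x,t)+(\rho,q)\cdot w'+o(h),$$
*uniformly over $|w'|\le h$ with $w(x,t)+w'\in\mathcal D$. In particular, almost everywhere,*
$$\partial_x\Phi=\sum_j\rho_j,\qquad\partial_t\Phi=q-\sum_jj\rho_j,\qquad q\ge\tau(t).$$

*(b) Almost everywhere, if $i<j$, $\rho_j>0$ and $\tau(t)>0$, then $\rho_i\ge\min\{1,\rho_j+\tau(t)\}$.*

*(c) For every test function $\varphi$ and every $j$,*
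$$\iint\varphi\rho_j\,dx\,dt=\int\!\!\int_{t_{j+1}}^{t_j}\varphi(\xi(t),t)\,dt\,d\mathbf m.$$

**Proof of (a).** Let $G^\epsilon(w)=\int G(w+\epsilon w')\zeta(w')\,dw'$, where $\zeta$ is a smooth probability density with compact support in the interior of $\mathcal D$. Subscripts on $G^\epsilon$ and $G$ denote partial derivatives. By (G1) and (G2), $0\le G^\epsilon_j\le1$, and $G^\epsilon_{ij}\le0$ for $i\ne j$.

On any translate of the plane $\{w(x,t)\}$, the chain rule gives
$$(\partial_t+j\partial_x)G_j^\epsilon=\sum_{i<n}(j-i)G^\epsilon_{ij}+G^\epsilon_{jb}\qquad(0\le j<n).\tag{3.1}$$
Multiply by $j+1$ and sum over $j$. The left side is the divergence of a bounded field. The right side becomes
$$\sum_{i<j}(j-i)^2G^\epsilon_{ij}+\sum_j(j+1)G^\epsilon_{jb},$$
and all its terms are nonpositive.

Let $\mathcal C=\{(a,b):a_j-a_{j+1}<b\text{ for all }j\}$. This open cone is invariant under translation along the plane. Integrating over a compact rectangle $R\subset\{t>0\}$, we get
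$$\iint_R|G_{ij}^\epsilon(w(x,t)+w')|\,dx\,dt\le C_R$$
for all distinct coordinates $i,j$, including $b$, and all small $w'\in\mathcal C$.

Fix a coordinate $j$. By the last bound, the map $w'\mapsto G_j^\epsilon(w(\cdot,\cdot)+w')\in L^1(R)$ is Lipschitz near $0$ on $\mathcal C\cap\{w'_j=0\}$, uniformly in $\epsilon$. By Fubini's theorem the same holds for $G_j$, outside a null set of $w'$. This map therefore has a limit as $w'\to0$. Call the limit $\rho_j$, or $q$ if $j=b$.

Any $w'\in\mathcal C$ is the sum of a vector with $j$-th coordinate zero and a vector of size $O(|w'|)$ in the plane. Translation is continuous in $L^1$. So $\nabla G(w(\cdot,\cdot)+w')\to(\rho,q)$ in $L^1(R)$ as $w'\to0$ in $\mathcal C$, outside a null set.

Average this over $|w'|\le h$ and pass to a subsequence. For almost every $(x,t)$, the mean of $|\nabla G(w(x,t)+w')-(\rho,q)(x,t)|$ over $\mathcal C\cap\{|w'|\le h\}$ tends to zero. Since $G$ is Lipschitz, the Arzelà–Ascoli theorem gives the expansion. The remaining assertions follow from Rademacher's theorem and (G3).

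**Proof of (b).** Call a set of $\Delta$-cubes a $(\Delta,\alpha,C)$-set if every ball of radius $r\ge\Delta$ contains at most a fraction $Cr^\alpha$ of them. Sets of tubes are measured in the same way, by slope and intercept. We use the following result.

> **Ren–Wang** [RW, Theorem 4.1]. Given $0<q\le1$, $0<\alpha\le2$ and $\varepsilon>0$, there is $\eta>0$ such that the following holds for small $\Delta$. Suppose that each square in a nonempty $(\Delta,\alpha,\Delta^{-\eta})$-set of squares in the unit square meets a nonempty $(\Delta,q,\Delta^{-\eta})$-set of tubes from a family $\mathcal T$. Then $|\mathcal T|\ge\Delta^{\varepsilon-q-\min\{\alpha,(\alpha+q)/2,1\}}$.

Take a point where (a) holds, with $q>0$ and $\rho_{i+1}>0$. Put $\alpha=\rho_i+\rho_{i+1}$. Given $\eta>0$, choose a small rational $h$ and a rational $w=(a,b)$ near $w(x,t)+2h(e_0+\dots+e_i+e_b)$ such that:

- $a_i-a_{i+1}=b$, and all other differences $a_j-a_{j+1}$ lie in $[0,b-h]$;
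- $|G(w+w')-G(w)-(\rho,q)\cdot w'|\le\eta h$ whenever $|w'|\le3h$ and $w+w'\in\mathcal D$.

Put $\Delta=\delta^h$. Fix a cell of $\mathcal P_w$, with left endpoint $s_*$, and a function $f_0$ occurring in it. For each element of the cell put $g=f-f_0$ and
$$z=\big(\delta^{-a_i}g^{(i)}(s_*),\ \delta^{-a_{i+1}}g^{(i+1)}(s_*)\big)\in[-1,1]^2,\qquad\theta=\delta^{-b}(s-s_*).$$
Taylor's formula and (2.1) give
$$\delta^{-a_i}g^{(i)}(\tilde s)=z_1+\theta z_2+O(\Delta)\qquad(|\tilde s-s|\le\delta^{b+h}).\tag{3.2}$$
Indeed, the second-order remainder is $O(\delta^{2b+a_{i+2}-a_i})$ if $i+2<n$, and $O(\delta^b)$ if $i+2=n$.

For $0\le r,r'\le h$, the partition with index $w+r(e_i+e_{i+1})+r'e_b$ records $z$ to precision $\delta^r$ and $\theta$ to precision $\delta^{r'}$. By uniformity, the $\Delta$-squares containing the points $z$ form a $(\Delta,\alpha,\Delta^{-O(\eta)})$-set. For each such square, the values of $\theta$ form a $(\Delta,q,\Delta^{-O(\eta)})$-set.

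Attach to each element the line $\{\tilde z:\tilde z_1+\theta\tilde z_2=z_1+\theta z_2\}$. By (3.2), the $\Delta$-tube of this line is determined by $\mathcal P_{w+h(e_i+e_b)}$. So there are at most $\Delta^{-\rho_i-q-O(\eta)}$ tubes.

The Ren–Wang theorem now gives $\rho_i\ge\min\{\alpha,(\alpha+q)/2,1\}$. Since $\alpha>\rho_i$, this means $\rho_i\ge\min\{1,\rho_{i+1}+q\}$. Iterating and using $q\ge\tau$ proves (b).

**Proof of (c).** Put $\rho_j^\epsilon=\epsilon+G_j^\epsilon(w(x,t))$. Start particles of speed $j$ with density $\rho_j^\epsilon(\cdot,0)$. Let a particle of speed $j$ drop to speed $i<j$ at rate $(j-i)|G^\epsilon_{ij}|/\rho^\epsilon_j$, and let it die at rate $|G^\epsilon_{jb}|/\rho^\epsilon_j$.

These rates are smooth and bounded, and (3.1) says that $\rho^\epsilon$ solves the forward equation of this Markov process. Hence (c) holds for $\rho^\epsilon$ and the law $\mathbf m^\epsilon$ of the process.

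The starting points have uniformly bounded density, and the times range over a compact space. So a subsequence of $\mathbf m^\epsilon$ converges vaguely. The inner integral in (c) is a compactly supported continuous function of the particle. Also $\rho_j^\epsilon\to\rho_j$ locally in $L^1$, by the proof of (a). Passing to the limit gives (c). ∎

Discard the particles with $t_0=0$. Disintegrating (c) gives three rules.

**(P1)** For almost every $t$, the particles of speed $j$ have density $\rho_j(\cdot,t)$. For every $t\ge0$, by right continuity, the living particles have density $\partial_x\Phi(\cdot,t)\le n$. In particular, particles start in $[0,\infty)$.

**(P2)** Fix $j'\neq j$. For almost every line $x=x_0+j't$, particles of speed $j$ cross it at rate $|j-j'|\rho_j$.

**(P3)** Almost every particle travels along lines for which (P2) holds. At almost every time when it has speed $j$, we have $\rho_j>0$ at its position, and hence $\rho_i\ge\tau$ there for all $i<j$.

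From now on, particles, times and lines are always chosen outside the exceptional null sets.

## 4. Furstenberg sets and incidences

Let $\Pi(x)=\mathbf m\{\xi(\infty)<x\}$ be the mass that comes to rest before $x$, and put $\pi=\min(1,\Pi')$. A particle that passes $x>0$ does so by time $x$. By (P1), (P2) and Theorem 5(a), for almost every $x>0$,
$$\Pi(x)=\Phi(x,0)-\int_0^x\sum_jj\rho_j(x,t)\,dt=\Phi(x,x)-\int_0^xq(x,t)\,dt.$$
By left continuity,
$$\Pi(x)+\Sigma(x)\le\Phi(x,x)\qquad\text{for all }x>0.\tag{4.1}$$

Particles of speed $0$ never move again, so $\rho_0(x,t)\le\pi(x)$. By Theorem 5(b), almost everywhere,
$$j\ge1,\quad\rho_j(x,t)>0,\quad\tau(t)>0\quad\Longrightarrow\quad\pi(x)\ge\min\{1,\rho_j(x,t)+\tau(t)\}.\tag{4.2}$$

**Proposition 6.** *Let $\alpha,\sigma>0$. If $\Phi(x,0)\ge\alpha x$ and $\Sigma(x)\ge\sigma x$ on $[0,1]$, then*
$$\Pi(1)\ge\min\Big\{\alpha,\frac{\alpha+(n-1)\sigma}n,1\Big\}.$$

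*Proof.* Suppose that $\Pi(1)<\beta$ for some $\beta$ smaller than the right side. Let $X$ minimize the lower semicontinuous function $\Pi(x)-\beta x$ on $[0,1]$. Then $X>0$ and $\Pi(X)\le\beta X$. With $c=1-\pi$, we also have
$$\int_x^Xc\ge(1-\beta)(X-x)\qquad(0\le x\le X).\tag{4.3}$$

Call a particle *escaping* if it starts before $X$ and reaches $X$. Let $(n-1)e$ be the density of the starting points of escaping particles. Then
$$(n-1)\int e\ge(\alpha-\beta)X>0.$$
Let $A$ and $Z$ be the closed supports of $e$ and of $c1_{[0,X]}$, and put $x_0=\min A$. By (4.3), $X\in Z$. We claim that
$$\int_{x_0}^X(e+c)\le(1-\sigma)(X-x_0).\tag{4.4}$$
Together with (4.3), this gives $0<\int e\le(\beta-\sigma)(X-x_0)$. Hence $\alpha-\beta\le(n-1)(\beta-\sigma)$, which contradicts the choice of $\beta$. It remains to prove (4.4).

*Step 1: one block.* We show that if $a\in A$, $z\in Z$ and $a\le z\le y\le X$, then
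$$\int_a^ze+\int_z^yc\le(1-\sigma)(y-a).\tag{4.5}$$

Consider an escaping particle that first reaches $y$ at time $T'\le1$. Along its path $c\le1-\tau$, by (4.2). Its speed is nonincreasing and $\Sigma(t)\ge\sigma t$, so
$$\int_0^{T'}(1-\tau)\dot\xi\,dt\le(1-\sigma)(y-\xi(0)).\tag{4.6}$$
If $\int_a^ze=0$, we obtain (4.5) by using particles that start near $a$.

Otherwise, by continuity, we may assume that $z$ is a generic point with $c(z)>0$. Sort the escaping particles that start in $[a,z]$ by the speed $j\in\{1,\dots,n-1\}$ at which they cross $z$. One class has mass at least $\int_a^ze$. Let $T$ be the essential supremum of its crossing times. By (4.2), $\rho_j(z,t)\le1-\tau(t)$. So (P2) gives
$$\int_a^ze\le j\int_0^T(1-\tau)\,dt.$$

Take a particle of this class that crosses $z$ at a time $T_1$ close to $T$. Before $T_1$ its speed is at least $j$. After $T_1$ we have $\int_z^yc\le\int_{T_1}^{T'}(1-\tau)\dot\xi\,dt$. Add the two bounds, apply (4.6), and let $T_1\to T$. This proves (4.5).

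*Step 2: $e+c\le1-\sigma$ almost everywhere on $A\cap Z$.* Differentiating (4.5) in the cases $a=z$ and $z=y$ gives $c\le1-\sigma$ and $e\le1-\sigma$ almost everywhere on $A\cap Z$. It remains to treat points where both $e$ and $c$ are positive.

There are generic times $t\to0$ with $\tau(t)\ge\sigma$. At such a time, the escaping particles to the left of $X$ have density at most $\sum_{j\ge1}\rho_j$. By (4.2), this is at most $(n-1)(\pi-\sigma)_+$ on $\{c>0\}$. These densities are bounded and converge weakly to $(n-1)e$. So $e\le(\pi-\sigma)_+$ almost everywhere on $\{c>0\}$, as required.

*Step 3: summation.* Let $J$ be a component of $(x_0,X)\setminus(A\cap Z)$. Its left endpoint is in $A$ and its right endpoint is in $Z$.

Remove from $J$ each gap of $A\cup Z$ that runs from a point of $Z\cap J$ on the left to a point of $A\cap J$ on the right. On these gaps $e=c=0$. They form a locally finite family in $J$, because $A$ and $Z$ are closed and disjoint there.

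What remains is a countable union of intervals with endpoints $a\in A$ and $y\in Z$, inside which no point of $Z$ precedes a point of $A$. For such an interval put $z=\inf(Z\cap(a,y])$. Then $c=0$ on $(a,z)$ and $e=0$ on $(z,y)$. So (4.5) gives $\int_a^y(e+c)\le(1-\sigma)(y-a)$. Summing these bounds and using Step 2 proves (4.4). ∎

**Proof of Theorem 1.** We may assume $v>0$. Take $0<\alpha<v$, $0<\sigma<u$ and $D>\dim_HE$. Put $S_f=\{s:(s,f(s))\in E\}$. For some $c>0$, the functions with $\mathcal H^\sigma_\infty(S_f)>c$ form a set of positive $\alpha$-dimensional Hausdorff content.

For any $l_0$, we can cover $E$ by dyadic squares of sides $2^{-l}$, $l\ge l_0$, using at most $2^{lD}$ squares of each size. Use countable subadditivity of content twice. We find a scale $\delta=2^{-l}$ and a set of functions of content $\gtrsim l^{-2}$, for each of which the $\delta$-squares cover a part of $S_f$ of content $\gtrsim l^{-2}$.

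We now apply the discrete Frostman lemma [FO, Proposition A.1]. It says that a bounded set of $\alpha$-content $\kappa$ contains $\gtrsim\kappa\delta^{-\alpha}$ $\delta$-separated points, with $O((r/\delta)^\alpha)$ of them in each ball of radius $r\ge\delta$. Apply it to the functions and, with exponent $\sigma$, to the covered part of each $S_f$.

As $l_0\to\infty$, the resulting pairs $(f,s)$ form a configuration. It satisfies $\Phi(x,0)\ge\alpha x$ and $\Sigma(x)\ge\sigma x$ on $[0,1]$, and $\Phi(1,1)\le D$. By (4.1), $D\ge\sigma+\Pi(1)$. Apply Proposition 6, and let $\alpha\to v$, $\sigma\to u$.

For circles, split them into arcs and localize the centres and radii. This gives countably many families of order 3, and the conclusion follows from countable stability of Hausdorff dimension. ∎

**Proof of Theorem 2.** Take a sequence of counterexamples, and let $\Omega$ be the set of incidences. Write $M\approx\delta^{-\mathsf m}$, $\mathsf f=\mathsf H(f)$ and $S=\Sigma(1)$. By separation, $|\Omega|\approx\delta^{-\mathsf f-S}$, and the total mass of particles is $\mathsf f$. The incidences are exact, so (4.1) gives $\Pi(\infty)+S\le\mathsf m$.

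If $S=0$, then $|\Omega|\lessapprox N$. Otherwise choose a time $T$ with $\tau(T)>0$ and $\Sigma(T)$ close to $S$. Let $m_j$ be the mass with speed $j$ at time $T$. By Theorem 5(b), the positive speeds present are $1,\dots,r-1$ for some $1\le r\le n$. The remaining particles are at rest, so
$$\Pi(\infty)\ge\mathsf f-\sum_{j\ge1}m_j.$$

For $1\le j<r$, take a nearly leftmost particle of speed $j$ at time $T$. Its speed has been at least $j$ throughout. By (4.2), the integral of $\pi$ over its past positions is at least $j\Sigma(T)$. To its right we have $\pi\ge\rho_j(\cdot,T)$. Hence
$$\Pi(\infty)\ge j\Sigma(T)+m_j.$$

Add these $r$ inequalities and let $\Sigma(T)\to S$. For some $r$ we obtain $r\mathsf m\ge\mathsf f+\binom{r+1}2S$, that is,
$$\mathsf f+S\le\frac{2}{r+1}\mathsf m+\Big(1-\frac2{r(r+1)}\Big)\mathsf f.$$
Since $\delta^{-\mathsf f}\lessapprox N$, this is a contradiction. ∎

## 5. Tangencies: proof of Theorem 3

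Keep each member of $\mathcal F_i$ independently with probability $1/\mu_i$. Each rectangle retains tangent curves from both families with probability $\gtrsim1$. So we may assume $\mu_1=\mu_2=1$ and $|\mathcal F_i|\le N$. After changing $K$, we may also assume that each $\mathcal F_i$ is $\delta^k$-separated.

Take a sequence of counterexamples. Let $\Omega=\mathcal R$ and $s=s_R$, and choose tangent curves $f_i\in\mathcal F_i$ for each rectangle. Taylor's formula gives
$$|(f_1-f_2)^{(j)}(s)|\lesssim\delta^{k-j}\quad(j<k),\qquad|(f_1-f_2)^{(k)}(s)|\gtrsim1.\tag{5.1}$$

Fix $\eta>0$. At the cost of a factor $\delta^{2n\eta}$ in $|\Omega|$, we may assume that each $f_i$ ranges over a set of diameter at most $\delta^\eta$. Uniformize for $(f_1,s)$ and $(f_2,s)$ simultaneously, obtaining functions $\Sigma_i$ and $\tau_i$. Write $|\Omega|\approx\delta^{-\mathsf r}$ and $N\approx\delta^{-\mathsf n}$. By incomparability, $f_i$ and the $\delta$-interval containing $s$ determine $R$. Hence
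$$\Sigma_i(1)\ge\mathsf r-\mathsf n.\tag{5.2}$$

By (5.1), the nondecreasing function $\Gamma(t)=\Phi(kt,t)$, $0\le t\le1$, is the same for both configurations. Put $Q=1+\binom{k+1}2$.

**Lemma 7.** *Let $\tilde\tau_i$ vanish on $[0,\eta]$ and satisfy $0\le\tilde\tau_i\le\tau_i$. Let $[T_0,T_1]\subset[0,1]$, and suppose that $\int_{T_0}^t\tilde\tau_1\ge\int_{T_0}^t\tilde\tau_2$ for all $t\in[T_0,T_1]$. Then*
$$\Gamma(T_1)-\Gamma(T_0)\ge QS,\qquad\text{where }S=\int_{T_0}^{T_1}\tilde\tau_2.$$
*The same holds with the indices exchanged.*

We first deduce the theorem. Put $\tilde\tau_1=\tau_11_{(\eta,1)}$ and $\tilde\tau_2=\lambda\tau_21_{(\eta,1)}$, and let $\tilde\Sigma_i(t)=\int_0^t\tilde\tau_i$. Choose $\lambda\in(1-\eta,1)$ so that $\{\tilde\Sigma_1=\tilde\Sigma_2>0\}$ is null. This is possible because these sets are disjoint for different $\lambda$.

Apply Lemma 7 on each component of $\{\tilde\Sigma_1\ne\tilde\Sigma_2\}\cap(0,1)$ and sum. By (5.2),
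$$\mathsf r\ge\Gamma(1)\ge Q\min_i\tilde\Sigma_i(1)\ge Q(\mathsf r-\mathsf n-2\eta).$$
So $\mathsf r\le\frac Q{Q-1}\mathsf n+O(\eta)$. Since $\frac Q{Q-1}=1+\frac2{k(k+1)}$, this is a contradiction for small $\eta$.

**Proof of Lemma 7.** We work in the particle system of $(f_1,s)$, which has finite mass. Use the coordinate $y=x-(k-1)t$. Call a particle *fast* while its speed is at least $k$. The coordinate $y$ increases while a particle is fast, and never increases afterwards.

By (P1), the living mass in $\{y\ge t\}$ at time $t$ is
$$\mathcal M(t)=\mathsf H(f_1)+\Sigma_1(t)-\Gamma(t).$$
It therefore suffices to show that
$$\mathcal M(T_0)-\mathcal M(T_1)\ge\binom{k+1}2S.\tag{5.3}$$

*Step 1: the second family supplies particles.* We claim that
$$\rho_{k-1}\ge\tau_2(y)\quad\text{almost everywhere on }\{\eta<y<1,\ y-\eta<t<y\}.\tag{5.4}$$

Let $w'$ have coordinates $a_j=(k-j)y$ for $j<k$, $a_j=\eta$ for $j\ge k$, and $b=y$. By (5.1), $f_2$ and $s_y$ determine $\mathcal P_{w'}$.

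Let $s_*$ be the left endpoint of $s_y$, and put $g=f_1-f_2$. Then
$$g^{(k-1)}(s_*)=g^{(k)}(s_*)(s_*-s)+O(\delta+\delta^{2y}).$$
Here $|g^{(k)}(s_*)|\sim1$, and $f_2$ and $s_y$ determine this number to within $\delta^\eta$. So for small $h$, $f_2$ and $\mathcal P_{w'+he_{k-1}}$ determine $s_{y+h}$. Conditioning on $f_2$ and $s_y$, we get
$$G(w'+he_{k-1})-G(w')\ge\Sigma_2(y+h)-\Sigma_2(y).$$
We have $w(x,t)+he_b\le w'$, with equality in coordinate $k-1$. So (G2) and Theorem 5(a) give (5.4).

Say that a particle has *mark* $\beta$ if it has a phase of speed $k-1$ on which $y=\beta$, and this phase lasts at least until time $\beta$. Let $J\subset(\eta,1)$ be an interval. By (5.4) and (P2), for almost every small $h>0$, the mass that crosses the line $y=t+h$ at speed $k-1$ with $y\in J$ is at least $\int_J\tau_2$. A particle that does so for a sequence $h\to0$ has a mark in $J$. By Fatou's lemma,
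$$\mathbf m\{\text{particles with a mark in }J\}\ge\int_J\tau_2.\tag{5.5}$$

*Step 2: a nested family of sets.* Assume $S>0$, and put $\epsilon=S/(L+1)$ with $L$ large. Choose $\beta_1<\dots<\beta_{L+1}\le T_1$ with $\int_{T_0}^{\beta_i}\tilde\tau_2=i\epsilon$. Choose generic times $\ell_1<\dots<\ell_L$ with
$$\tau_1(\ell_i)>0,\qquad i\epsilon-\epsilon^2<\int_{T_0}^{\ell_i}\tilde\tau_1<i\epsilon.$$
The hypothesis of the lemma gives $\ell_i<\beta_i$.

Let $y^*(t)$ be the essential infimum of $y$ over the particles that are fast at time $t$, or $\infty$ if there are none. This function is nondecreasing, and $y^*(t)\ge t$. Put
$$\ell_0=y_0=T_0,\qquad y_i=\min\{\beta_{i+1},y^*(\ell_i)\}\quad(1\le i\le L).$$

Let $\mathcal S_i$ be the set of particles that are alive at time $\ell_i$ and have $y\ge y_i$. A particle with $y<y_i$ at that time is not fast, so it keeps $y<y_i$ forever. Hence the sets $\mathcal S_i$ decrease, $\mathbf m(\mathcal S_0)=\mathcal M(T_0)$, and $\mathbf m(\mathcal S_L)\ge\mathcal M(T_1)$. For the same reason, any particle that is alive with $y\ge y_{i-1}$ at some time after $\ell_{i-1}$ belongs to $\mathcal S_{i-1}$.

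*Step 3: each step loses mass.* We show that
$$\mathbf m(\mathcal S_{i-1}\setminus\mathcal S_i)\ge\binom{k+1}2(\epsilon-\epsilon^2).\tag{5.6}$$

Suppose first that $y^*(\ell_i)\le\beta_{i+1}$. Take a particle that is fast at time $\ell_i$, with $y$ arbitrarily close to $y_i$. During $[\ell_{i-1},\ell_i]$ it is fast and has $y\ge y_{i-1}$. By (P2) and (P3), it overtakes particles of speed less than $k$ at rate at least
$$\sum_{j<k}(k-j)\tau_1=\binom{k+1}2\tau_1.$$
Each of these is overtaken only once and belongs to $\mathcal S_{i-1}$. At time $\ell_i$ it is dead or behind our particle. Living particles have bounded density, so (5.6) follows.

Now suppose that $y^*(\ell_i)>\beta_{i+1}$. By (5.5), the particles with marks in $(\beta_i,\beta_{i+1})$ have mass at least $\epsilon$. At time $\ell_i$ they have speed at least $k-1$ and $y<\beta_{i+1}$, so they are not fast. They therefore have speed exactly $k-1$, and $y$ equals the mark.

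Take a nearly leftmost one. During $[\ell_{i-1},\ell_i]$ it has speed at least $k-1$, and
$$y\ge\min\{\beta_i,y^*(\ell_{i-1})\}\ge y_{i-1}.$$
As before, it overtakes mass at least $\binom k2(\epsilon-\epsilon^2)$ of particles of speed less than $k-1$.

At time $\ell_i$, the interval between this particle and $y_i$ carries mass nearly $\epsilon$, or more, at speed $k-1$. Since $\tau_1(\ell_i)>0$, Theorem 5(b) shows that it carries at least as much at each lower speed. These particles are distinct from the overtaken ones, and both groups lie in $\mathcal S_{i-1}\setminus\mathcal S_i$. Since $\binom k2+k=\binom{k+1}2$, we again obtain (5.6).

Summing (5.6) and letting $L\to\infty$ proves (5.3). ∎

## 6. Maximal functions: proof of Theorem 4

Define $\nu(s)\in\mathbb R^d$ by $\nu\cdot\gamma^{(i)}=0$ for $1\le i<d$ and $\nu\cdot\gamma^{(d)}=1$. Differentiating shows that, for $i\ge1$, $\nu^{(j)}\cdot\gamma^{(i)}$ is $0$ if $i+j<d$ and $\pm1$ if $i+j=d$. So $\nu,\dots,\nu^{(d-1)}$ is a basis. The functions $f_z(s)=z\cdot\nu(s)$, with $z$ bounded, therefore form a family of order $d$. Also
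$$(\gamma(\tilde s)-\gamma(s))\cdot\nu^{(j)}(s)=O(|\tilde s-s|^{d-j}).\tag{6.1}$$

### Necessity

The function $\nu\cdot\gamma$ cannot vanish on an interval, since differentiation would then force $\gamma=0$ there. Choose $s_*$ with $\chi(s_*)>0$ and $\nu(s_*)\cdot\gamma(s_*)\ne0$. Let $N$ be the $\delta$-covering number of $U$.

If $F$ is the indicator of a ball of radius $C\delta$, then $M_UF\gtrsim\delta$ on $\gtrsim N$ disjoint tubes of volume $\sim\delta^{d-1}$. This forces $p\ge1+\beta$.

If $F$ is the indicator of $\{|z|\le C,\ |z\cdot\nu(s_*)|\le C\delta\}$, then $M_UF\gtrsim\delta^{1/d}$ on a set of measure $\gtrsim N\delta$. This forces $p\ge d\beta$.

### Sufficiency

By increasing $\beta$ slightly if it is less than 1, we may assume that $0<\beta\le1$ and that $U$ has $r$-covering number $O(r^{-\beta})$. Put $p=\max\{1+\beta,d\beta\}$.

Let $\mathcal A$ be the set of nonzero $a=(a_0,\dots,a_{d-1})$ for which the sequence $(a_0,\dots,a_{d-1},0)$ is concave and nonincreasing. All coordinates of such an $a$ are positive. Define
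$$B_a(s)=\{z:|z\cdot\nu^{(j)}(s)|\le\delta^{a_j}\text{ for }j<d\},$$
$$M^aF(z)=\sup_{\lambda\in U}\int_0^1\frac1{|B_a(s)|}\int_{B_a(s)}|F(z+\lambda\gamma(s)+z')|\,dz'\,ds,$$
$$\kappa(a)=\limsup_{\delta\to0}\frac{\log\|M^a\|_{p\to p}}{\log(1/\delta)}.$$

We will show that $\kappa(a)\le0$ for all $a\in\mathcal A$. This is enough. The case $a=\mathbf 1$ shows that the part of $M_U$ at frequency $2^l$ has $L^p$ norm $O(2^{\varepsilon l})$ for every $\varepsilon>0$. On $L^{p_1}$, for every sufficiently large finite $p_1$, that part has norm $O(2^{-cl})$ with $c>0$, by local smoothing [KLO2, GMO] and Sobolev embedding. Interpolating and summing in $l$ gives boundedness for all exponents greater than $p$.

*Step 1: an extremal box.* The function $\kappa$ is homogeneous of degree one, and $\kappa(a)\le\kappa(a')+|a-a'|$ when $a'\le a$. Comparing with slightly smaller multiples of $a$ shows that $\kappa$ is continuous, and that it is unchanged when the boxes are enlarged by a constant factor.

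Suppose that the maximum $\kappa_0$ of $\kappa$ on $\{|a|=1\}$ is positive, and let it be attained at $a$. Put $T=a_{d-1}$. By concavity, $a_j\le(d-j)T$ and $(a,T)\in\mathcal D$.

We claim that $a_{d-2}=2T$. If not, $a'=a-he_{d-1}$ lies in $\mathcal A$ for small $h>0$. Consider an interval of $s$ of length $\delta^{T-h}$. By (2.1) and (6.1), its contribution to the kernel of $M^a$ is supported in a translate of $CB_{a'}$. Since $\gamma'\cdot\nu^{(d-1)}=\pm1$, this contribution is bounded by $C\delta^T/|B_a|\sim\delta^{T-h}/|B_{a'}|$. Hence $\kappa_0\le\kappa(a')\le(1-h)\kappa_0$, a contradiction. This proves the claim. In particular $dT<1$.

*Step 2: an extremal configuration.* Let $Z_1,Z_2\subset\delta\mathbb Z^d$ be bounded, and let $\lambda:Z_1\to U$. For $a'\in\mathcal A$ with $a'\le a$ and $a'_{d-1}=T$, put
$$\Omega(a')=\big\{(z_1,z_2,s)\in Z_1\times Z_2\times(\delta^T\mathbb Z\cap[0,1]):\ z_2-z_1-\lambda(z_1)\gamma(s)\in CB_{a'}(s)\big\},$$
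$$I(a')=\delta^{2d+T-|a'|}|\Omega(a')|,\qquad W=\delta^d|Z_1|^{1-1/p}|Z_2|^{1/p}.$$
Moving $z_i$ by $\delta$, $s$ by $\delta^T$, or $\lambda$ by $\delta^{a_0}$ only changes the constant $C$. So $I(a')$ discretizes the bilinear form of the linearized operator $M^{a'}$. For every fixed $C$,
$$I(a')\lessapprox\delta^{-\kappa_0|a'|}W.\tag{6.2}$$
Conversely, localize $M^a$, dualize, and pigeonhole the values of the two functions. Along a sequence $\delta\to0$, this gives $Z_1$, $Z_2$ and a map $\lambda$ with $O(\delta^{-\beta a_0})$ values such that
$$I(a)\gtrapprox\delta^{-\kappa_0}W.\tag{6.3}$$

Uniformize $\Omega(a)$ for both $(f_{z_1},s)$ and $(f_{z_2},s)$. Include in the list the partition by $\lambda$, and all indices $w$ with coordinates in the field $\mathbb Q(a_0,\dots,a_{d-1})$. All fibres of $\lambda$ then have the same functions $G^i$, $\Sigma_i$, $\tau_i$ for $i=1,2$. These do not depend on $b$ for $b\ge T$. Put
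$$\mathsf h_i=G^i(\mathbf 1,T)-G^i(a,T),\qquad V_i=d-1-\mathsf h_i\ge0,\qquad L_i=T-\Sigma_i(T)\ge0.$$

The triple $(\lambda,z_1,s)$ determines the cell of $z_2$ in $\mathcal P_{(a,T)}$, and symmetrically. Counting the triples that occur in the uniformized set, we get
$$|\Omega(a)|\lessapprox\delta^{-\mathsf h_i}\,\#\{(\lambda,z_{3-i},s)\}.\tag{6.4}$$
With $\Lambda_1=L_1+V_2$ and $\Lambda_2=L_2+V_1$, it follows that
$$I(a)\lessapprox\delta^{d+\Lambda_1}|Z_1|,\qquad I(a)\lessapprox\delta^{d+\Lambda_2-\beta a_0}|Z_2|.\tag{6.5}$$

*Step 3: extremality forces a density below one.* Fix $i$, and drop it from $G^i$ and $\tau_i$. Put
$$x(t)=\max_j(a_j+jt).$$
Then $x(0)=a_0$ and $x(T)=dT<1$. For all but finitely many $t\in(0,T)$, the maximum is attained at a unique index $j$. We have $j\le d-2$, because $a_{d-2}=2T$. We claim that for almost every such $t$ and all small $h$,
$$\int_0^h\rho_j(x(t)-r,t)\,dr\le(1-\kappa_0)h.\tag{6.6}$$

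For small $h$, $a'=a-he_j$ lies in $\mathcal A$. Write $w(x(t)-h,t)=(\hat a,t)$. Then $\hat a_j=a'_j$, and $\hat a_m\ge a_m$ for $m\ne j$.

First let $t$ and $h$ be rational. A cell of $\mathcal P_{(a',T)}$ meets $\approx\delta^{-(G(\hat a,T)-G(a',T))}$ cells of $\mathcal P_{(\hat a,t)}$, all with the same interval $s_t$. Each of these contains $\approx\delta^{-(G(\mathbf 1,t)-G(\hat a,t))}$ different points $z_i$. By (2.1), all these points lie in one translate of $CB_{a'}(s)$.

So, after enlarging $C$, every triple $(\lambda,z_{3-i},s)$ extends to $\gtrapprox\delta^{-\mathsf N}$ elements of $\Omega(a')$, where
$$\mathsf N=G(\hat a,T)-G(a',T)+G(\mathbf 1,t)-G(\hat a,t).$$
Comparing with (6.2)–(6.4) gives $\mathsf N-\mathsf h_i\le(1-\kappa_0)h$. Put $D_b(c)=G(c,b)-G(c,T)$. By (G2), this is nondecreasing in $c$ when $b\le T$. Our inequality reads
$$G(a,T)-G(a',T)+D_t(\mathbf 1)-D_t(\hat a)\le(1-\kappa_0)h.\tag{6.7}$$
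By continuity it also holds for real $t$ and $h$.

Now let $c=\hat a+r\mathbf 1$ with $0<r<h$, and let $b=t+\epsilon$ with $\epsilon$ small. By (G2),
$$G(c+\epsilon e_j,b)-G(c,b)\le\big[G(a'+(r+\epsilon)e_j,T)-G(a'+re_j,T)\big]+\big[D_b(c+\epsilon\mathbf 1)-D_b(c)\big].$$
Divide by $\epsilon$ and use Theorem 5(a). For almost every $r$,
$$\rho_j(x(t)-h+r,t)\le\frac d{dr}\big[G(a'+re_j,T)+D_t(\hat a+r\mathbf 1)\big].$$
Integrate over $r$, and use $\hat a+h\mathbf 1\le\mathbf 1$ and (6.7). This gives (6.6).

*Step 4: the boxes are sparsely filled.* Put $\psi(y)=G(1,\dots,1,y,1)$, where $y$ is the coordinate $a_{d-1}$. By (G2) and Theorem 5(a),
$$\psi'(x-(d-1)t)\le\rho_{d-1}(x,t)$$
almost everywhere on $\{0<(d-1)t<x<1\}$. By Theorem 5(b), $\rho_{d-1}\le1-\tau$ wherever $\rho_j<1$ for some $j\le d-2$.

Put $y(t)=x(t)-(d-1)t$. This function decreases from $a_0$ to $T$, with $1\le|y'|\le d-1$. By (6.6), $\psi'\le1-\tau(t)$ on a subset of $[y(t)-h,y(t)]$ of measure at least $\kappa_0h$. The Lebesgue differentiation theorem then gives $\psi'(y(t))\le1-\tau(t)$ for almost every $t\in(0,T)$.

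By (G1), $\mathsf h_i\le\sum_{j\le d-2}(1-a_j)+\psi(1)-\psi(T)$. Therefore
$$V_i\ge\int_T^1(1-\psi')\ge\int_0^T\tau_i\,|y'|\,dt.$$
Using the two bounds on $|y'|$, we obtain for $i=1,2$
$$V_i+L_i\ge T,\qquad V_i+(d-1)L_i\ge a_0-T.\tag{6.8}$$

*Step 5: conclusion.* Add the first inequality of (6.8) for one index to the second for the other. This gives
$$\Lambda_1+(d-1)\Lambda_2\ge a_0,\qquad(d-1)\Lambda_1+\Lambda_2\ge a_0.$$
Hence $\theta\Lambda_1+(d-\theta)\Lambda_2\ge a_0$ for $1\le\theta\le d-1$.

Take $\theta=\max\{1,d-1/\beta\}$. Then $\beta\theta=p-1$ and $\beta(d-\theta)\le1$, so
$$(p-1)\Lambda_1+\Lambda_2\ge\beta a_0.$$
The geometric mean of the bounds (6.5), with weights $1-1/p$ and $1/p$, now gives $I(a)\lessapprox W$. This contradicts (6.3). ∎

## References

[AS] B. Aronov, M. Sharir, *Cutting circles into pseudo-segments and improved bounds for incidences*, Discrete Comput. Geom. 28 (2002).

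[BGHS] D. Beltran, S. Guo, J. Hickman, A. Seeger, *Sharp $L^p$ bounds for the helical maximal function*, arXiv:2102.08272.

[Be] A. S. Besicovitch, *On the density of the sum of two sequences of integers*, J. London Math. Soc. 10 (1935).

[Bo] J. Bourgain, *Averages in the plane over convex curves and maximal operators*, J. Analyse Math. 47 (1986).

[Br] Y. Brenier, *Averaged multivalued solutions for scalar conservation laws*, SIAM J. Numer. Anal. 21 (1984).

[CPZ] A. Cohen, C. Pohoata, D. Zakharov, *Lower bounds for incidences*, Invent. Math. (2025).

[Cut] *Cutting circles and parabolas into fewer pseudosegments*, arXiv:2612.08300.

[ESZ] J. Ellenberg, J. Solymosi, J. Zahl, *New bounds on curve tangencies and orthogonalities*, Discrete Anal. (2016).

[FLO] K. Fässler, J. Liu, T. Orponen, *On the Hausdorff dimension of circular Furstenberg sets*, Discrete Anal. (2024).

[FO] K. Fässler, T. Orponen, *On restricted families of projections in $\mathbb R^3$*, Proc. London Math. Soc. 109 (2014).

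[GHORT] J. Green, T. Harris, Y. Ou, K. Ren, S. Tammen, *Incidence bounds related to circular Furstenberg sets*, preprint (2025).

[GLYZ] S. Guo, Z. K. Li, P.-L. Yung, P. Zorin-Kranich, *A short proof of $\ell^2$ decoupling for the moment curve*, Amer. J. Math. 143 (2021).

[GMO] S. Gan, D. Maldague, C. Oh, *Sharp local smoothing estimates for curve averages*, arXiv:2507.09696.

[GOS] S. Gan, C. Oh, J. Shin, *Sharp helical maximal estimates in all dimensions*, arXiv:2610.37250.

[KLO1] H. Ko, S. Lee, S. Oh, *Maximal estimates for averages over space curves*, Invent. Math. 228 (2022).

[KLO2] H. Ko, S. Lee, S. Oh, *Sharp smoothing properties of averages over curves*, Forum Math. Pi 11 (2023).

[Li] J. Liu, *Dimension estimates on circular $(s,t)$-Furstenberg sets*, Ann. Fenn. Math. 48 (2023).

[LPT] P.-L. Lions, B. Perthame, E. Tadmor, *A kinetic formulation of multidimensional scalar conservation laws and related equations*, J. Amer. Math. Soc. 7 (1994).

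[MO] D. Maldague, A. Ortiz, *Tangency counting for well-spaced circles*, arXiv:2504.14118.

[MT] A. Marcus, G. Tardos, *Intersection reverse sequences and geometric applications*, J. Combin. Theory Ser. A 113 (2006).

[OS] T. Orponen, P. Shmerkin, *Projections, Furstenberg sets, and the ABC sum-product problem*, arXiv:2301.10199.

[RS] J. Roos, A. Seeger, *Problems on spherical maximal functions*, arXiv:2511.11283.

[RW] K. Ren, H. Wang, *Furstenberg sets estimate in the plane*, arXiv:2308.08819.

[SWW] A. Seeger, S. Wainger, J. Wright, *Pointwise convergence of spherical means*, Math. Proc. Cambridge Philos. Soc. 118 (1995).

[SZ] M. Sharir, J. Zahl, *Cutting algebraic curves into pseudo-segments and applications*, J. Combin. Theory Ser. A 150 (2017).

[Wa] R. Wan, *Sharp maximal function estimates for Hilbert transforms along monomial curves in higher dimensions*, arXiv:2305.09110.

[W1] T. Wolff, *Recent work connected with the Kakeya problem*, in Prospects in Mathematics, Amer. Math. Soc. (1999).

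[W2] T. Wolff, *Local smoothing type estimates on $L^p$ for large $p$*, Geom. Funct. Anal. 10 (2000).

[X] X. Xie, *Falconer estimate for circular and cinematic Furstenberg problem*, arXiv:2610.35213.

[Z] J. Zahl, *On maximal functions associated to families of curves in the plane*, arXiv:2307.05894.
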